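\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{notation}{Notation}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\card}{\mathrm{card}}
\newcommand{\odd}{\mathrm{odd}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cW}{\mathcal{W}}

\begin{document}
\title{An o-minimal Szemer\'edi-Trotter theorem in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an incidence bound for definable relations between sets of arbitrary dimensions, in any o-minimal structure. If both sets have dimension at most $d$, then a $K_{u,u}$-free incidence graph on $m+n$ points has $O((mn)^{d/(d+1)}+m+n)$ edges, and no smaller exponent works for all $u$. For semi-algebraic relations the upper bound was known through polynomial partitioning. We replace that tool by a container lemma for definable families, which uses only the order of the structure.
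\end{abstract}

\maketitle

\section{Introduction}
Most upper bounds in incidence geometry are modelled on the following theorem of Szemer\'edi and Trotter.

\begin{theorem}\cite{ST}\label{thm:st}
The number of incidences between $m$ points and $n$ lines in $\mathbb{R}^2$ is $O(m^{2/3}n^{2/3}+m+n)$.
\end{theorem}

Fox, Pach, Sheffer, Suk and Zahl \cite{FPSSZ} extended Theorem \ref{thm:st} to every semi-algebraic relation $V\subset\mathbb{R}^{d_1}\times\mathbb{R}^{d_2}$. If $P$ and $Q$ have $m$ and $n$ points, and the bipartite graph $V\cap(P\times Q)$ contains no $K_{u,u}$, then
\begin{equation}\label{eq:fox}
\card(V\cap(P\times Q))\le C\cdot\Big(m^{\frac{d_2(d_1-1)}{d_1d_2-1}}\,n^{\frac{d_1(d_2-1)}{d_1d_2-1}}+m+n\Big),
\end{equation}
where $C$ depends on $V$ and $u$. Their bound carried an extra $\varepsilon$ in the exponent unless $d_1=d_2=2$, and this was removed by Tidor and Yu \cite{TY}. Relations of higher arity are treated in \cite{Do,TY}. These proofs rest on polynomial partitioning \cite{GK}, and hence on bounds of B\'ezout type, which fail in general o-minimal structures \cite{GKP}. The lack of an o-minimal substitute is a long-standing obstacle; see \cite{LNV}, where partitioning theorems are proved for Pfaffian sets.

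For o-minimal structures over real closed fields, Basu and Raz \cite{BR} settled the two-dimensional case. They showed that a definable relation between sets of dimension at most two either obeys the bound of Theorem \ref{thm:st}, or contains a product of two infinite definable sets. Independently, Chernikov, Galvin and Starchenko \cite{CGS} used cuttings to prove \eqref{eq:fox} when $d_1=2$. In higher dimensions the method of cuttings is limited by the size of the available cell decompositions. Anderson \cite{And}, following \cite{CEGS}, obtained $O(r^{2d-2})$ cells for $r$ definable sets in dimension $d$, whereas \eqref{eq:fox} would require $O(r^d)$. For $d_1=d_2=d$ and $m=n$, the argument of \cite{CGS} then gives the exponent $2-\frac{3d-4}{2d^2-2d-1}$ instead of $2-\frac{2}{d+1}$; for $d=3$ this is $17/11$ instead of $3/2$. Tong \cite{Tong} obtained bounds in any arity in terms of the exponents in the distal regularity lemma.

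In this paper we prove \eqref{eq:fox}, with no loss, in all dimensions and all o-minimal structures. We also show that it is optimal when $d_1=d_2$.

\subsection{Main Results}
Throughout, $M$ is an o-minimal structure on a dense linear order without endpoints (see \cite{Dries}), and definable sets may involve parameters. No field structure is assumed. The main theorem of \cite{BR} is the case $d_1=d_2=2$ of the following statement.

\begin{theorem}\label{thm:dichotomy}
Let $d_1,d_2\ge2$, let $E_1,E_2$ be definable sets with $\dim(E_i)\le d_i$, and let $V\subset E_1\times E_2$ be definable. Then exactly one of the following holds.
\begin{enumerate}[(i)]
\item There is a constant $C$ such that \eqref{eq:fox} holds for all finite $P\subset E_1$ and $Q\subset E_2$, with $m=\card(P)$ and $n=\card(Q)$.
\item There are definable sets $\alpha\subset E_1$ and $\beta\subset E_2$ of positive dimension with $\alpha\times\beta\subset V$.
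\end{enumerate}
\end{theorem}

Theorem \ref{thm:dichotomy} will follow from a more precise bound, whose hypothesis concerns only the finite graph. We call $V\cap(P\times Q)$ \emph{$K_{u,v}$-free} if it contains no product $A\times B$ with $\card(A)=u$ and $\card(B)=v$.

\begin{theorem}\label{thm:main}
Let $V\subset E_1\times E_2$ be as in Theorem \ref{thm:dichotomy}. There is a constant $C$ with the following property. If $P\subset E_1$ and $Q\subset E_2$ have $m$ and $n$ points, $u,v\ge1$, and $V\cap(P\times Q)$ is $K_{u,v}$-free, then
\[
\card(V\cap(P\times Q))\le C\cdot\Big(mn\Big(\frac um\Big)^{\frac{d_2-1}{d_1d_2-1}}\Big(\frac vn\Big)^{\frac{d_1-1}{d_1d_2-1}}+vm+un\Big).
\]
\end{theorem}

For $d_1=d_2=d$ the first term is $(uv)^{1/(d+1)}(mn)^{d/(d+1)}$. It is matched by a single semi-algebraic relation.

\begin{theorem}\label{thm:lower}
Let $d\ge2$ and
\[
V=\{(x,y)\in\mathbb{R}^d\times\mathbb{R}^d\mid |x_1y_1+\dots+x_{d-1}y_{d-1}+x_d+y_d|\le1\}.
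\]
There is $c_d>0$ such that, whenever $2d+2\le u\le m$ and $2d+2\le v\le n$, there are sets $P,Q\subset\mathbb{R}^d$ of $m$ and $n$ points for which $V\cap(P\times Q)$ is $K_{u,v}$-free and
\[
\card(V\cap(P\times Q))\ge c_d\cdot(uv)^{\frac1{d+1}}(mn)^{\frac d{d+1}}\cdot m^{-2/u}n^{-2/v}.
\]
\end{theorem}

We obtain Theorem \ref{thm:main} from the following result on relations of any arity.

\begin{theorem}\label{thm:box}
Let $k\ge2$ and $d_1,\dots,d_k\ge2$. Let $V\subset E_1\times\dots\times E_k$ be definable, where $E_i$ is definable and $\dim(E_i)\le d_i$. There is $c>0$ with the following property. Let $P_i\subset E_i$ be sets of $n_i\ge1$ points, let $r_1,\dots,r_k\ge1$ be real numbers, and put $r=r_1\cdots r_k$. If
\[
\card(V\cap(P_1\times\dots\times P_k))\ge n_1\cdots n_k/r,
\]
then there are $A_i\subset P_i$ with $A_1\times\dots\times A_k\subset V$ and $\card(A_i)\ge c\,r_i^{d_i-1}r^{-d_i}n_i$ for every $i$.
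\end{theorem}

\begin{remark}(Tightness).
Let $d_1=d_2=d$. Taking $u=v$ large and fixed in Theorem \ref{thm:lower} shows that the exponent $d/(d+1)$ cannot be replaced by a smaller one independent of $u$. If $u\ge\log m$ and $v\ge\log n$, then $m^{-2/u}n^{-2/v}\ge e^{-4}$, so the first term of Theorem \ref{thm:main} is attained up to a constant factor. The other two terms are attained by $K_{m,v-1}$ and $K_{u-1,n}$.

We do not claim optimality when $d_1\ne d_2$; better bounds are known for algebraic plane curves \cite{SZ}. Also, the relation in Theorem \ref{thm:lower} falls under case (ii) of Theorem \ref{thm:dichotomy}, so it does not decide whether case (i) can be improved for $d\ge3$.
\end{remark}

\begin{remark}
Theorem \ref{thm:box} yields the bound \eqref{eq:hyper} below in every arity. If all $d_i=d$, all $n_i=n$, and $V\cap(P_1\times\dots\times P_k)$ contains no product of $k$ sets of size $u$, this bound is
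\[
O\Big(n^k(u/n)^{\frac{k}{(k-1)d+1}}\Big).
\]
The exponent of $n$ is the one proved for semi-algebraic relations in \cite{TY}. For $k\ge3$ the power of $u$ is smaller than the one obtained there.
\end{remark}

\begin{remark}
When $E_i=M^{d_i}$, the proofs of Theorems \ref{thm:main} and \ref{thm:box} use only that the members of a definable family of subsets of $M$ have boundedly many convex components. In this form the two theorems hold in every weakly o-minimal theory.
\end{remark}

We first deduce Theorems \ref{thm:main} and \ref{thm:dichotomy} from Theorem \ref{thm:box} and Lemma \ref{lem:dense} below.

\begin{proof}[Proof of Theorem \ref{thm:main}]
We work in the setting of Theorem \ref{thm:box}. Suppose that $V\cap(P_1\times\dots\times P_k)$ has $w\,n_1\cdots n_k>0$ elements and contains no product of sets of sizes $u_1,\dots,u_k$. Put
\[
e_i=\frac1{d_i-1},\qquad \tau_i=\max\Big\{1,\Big(\frac{u_i}{c\,w^{d_i}n_i}\Big)^{e_i}\Big\}.
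\]
If $\tau_1\cdots\tau_k\le1/w$, choose $r_i\ge\tau_i$ with $r_1\cdots r_k=1/w$. Theorem \ref{thm:box} then gives a product with $\card(A_i)\ge u_i$ for all $i$, a contradiction. Hence $\tau_1\cdots\tau_k>1/w\ge1$, and $I=\{i\mid\tau_i>1\}$ is nonempty. Since $d_ie_i=1+e_i$, the inequality $\prod_{i\in I}\tau_i>1/w$ rearranges to
\begin{equation}\label{eq:hyper}
w<\prod_{i\in I}\Big(\frac{u_i}{c\,n_i}\Big)^{e_i/e_I},\qquad\text{where } e_I=\card(I)-1+\sum_{i\in I}e_i.
\end{equation}
For $k=2$, the cases $I=\{1,2\}$, $\{2\}$, $\{1\}$ give the three terms of the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dichotomy}]
The cases exclude each other, since \eqref{eq:fox} is $o(n^2)$ for $m=n$. If, for some $u$, the set $V$ contains no product of two sets of size $u$, then (i) follows from Theorem \ref{thm:main}. Otherwise, for each $u$ take such a product, and apply Lemma \ref{lem:dense} with $\eta=1$ to the uniform distributions on its factors. We get $D_1\times D_2\subset V$, where $D_1,D_2$ have at least $cu$ elements each and belong to definable families. Neither $c>0$ nor these families depend on $u$. The finite members of a definable family have bounded cardinality \cite[Chapter 3]{Dries}. So $D_1$ and $D_2$ are infinite for large $u$, and (ii) holds.
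\end{proof}

\subsection{Outline of the proof of Theorem \ref{thm:box}}
Let $V\subset M^d\times Y$ have fibers $V_x\subset Y$. A cutting of optimal size would split the points $x$ into $O(r^d)$ classes, in each of which $V_x$ varies only inside one subset of $Y$ of measure $1/r$. We do not construct such a cutting. Instead, Lemma \ref{lem:container} provides $O(r^d)$ sets of measure at most $1/r$, and allows each point to use a bounded number of them. For counting incidences this is just as good.

The vertical decomposition of \cite{CEGS,And} traps a point between a floor and a ceiling taken from a sample of size about $r$, and then recurses on the pair. This costs a factor $r^2$ per dimension. We recurse on the floor and on the ceiling \emph{separately}, which costs only a factor $r$. The two recursions return two approximations $B^-,B^+$ of $V_x$, and there are too many possible pairs for us to list the sets $B^-\sd B^+$. We therefore round every approximation according to its trace on a second, smaller sample. Usually $B^-$ and $B^+$ are rounded to the same set $B$, and then each of $B^-\sd B$ and $B^+\sd B$ depends on only one member of the pair. The rounding (Lemma \ref{lem:round}) comes from the work of Haussler, Littlestone and Warmuth \cite{HLW,Hau}.

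In Section \ref{sec:box} we use the containers to pass to a box in which the density of $V$ is larger by a factor of about $r$. Doing this once for each factor, as in the usual primal-dual arguments, makes the density constant, and that case is known (Lemma \ref{lem:dense}). Theorem \ref{thm:lower} is proved in Section \ref{sec:lower}, by adapting the point-slab configurations used for range searching lower bounds \cite{Cha,CR}.

\section{Containers for definable families}\label{sec:containers}

\begin{notation}
The letter $Y$ denotes a Cartesian power of $M$. For $V\subset M^d\times Y$ we write $V_x=\{y\mid(x,y)\in V\}$. A \emph{distribution} is a finitely supported probability measure.

A \emph{format} of a definable set is a finite list of formulas, one of which defines the set for some values of its parameters. In this section and the next, constants (including those in $O(\cdot)$) depend only on the dimensions, on a format of $V$, and on $\eta$ when it appears. A set has \emph{bounded format} if it has a format depending only on these data. In particular, nothing depends on the parameters used to define $V$.
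\end{notation}

The following lemma is our main tool. Put $N_d=2^{d+1}-2$, so that $N_0=0$ and $N_d=2N_{d-1}+2$.

\begin{lemma}[{\bf container lemma}]\label{lem:container}
Let $V\subset M^d\times Y$ be definable, let $\mu,\nu$ be distributions on $M^d$ and $Y$, and let $0<\eta\le1\le r$. There are families $\cB,\cC$, each consisting of $O(r^d)$ subsets of $Y$ of bounded format, such that:
\begin{enumerate}[(a)]
\item $\nu(D)\le1/r$ for every $D\in\cC$;
\item for every $x$ in a set of $\mu$-measure at least $1-\eta$, there is $B\in\cB$ such that $V_x\sd B$ is covered by at most $N_d$ members of $\cC$.
\end{enumerate}
\end{lemma}

\subsection{Preliminaries on monotone relations}
For $d\ge1$ we write the points of $M^d$ as $x=(x',t)$, with $t\in M$.

\begin{definition}
A set $V\subset M^d\times Y$ is \emph{monotone} if $I(x',y)=\{t\mid(x',t,y)\in V\}$ is closed downwards in $M$, for all $x'$ and $y$.
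\end{definition}

As in \cite{ADHMS,And}, we reduce to monotone sets by taking Boolean combinations. Given distinct $c_1,\dots,c_L\in M$ and $D\subset Y\times M$, let $\odd(D)$ (resp.\ $\pr(D)$) be the set of $y\in Y$ such that $(y,c_l)\in D$ for an odd number of indices $l$ (resp.\ for some $l$). Let $\tilde\nu$ be the product of $\nu$ and the uniform distribution on $\{c_1,\dots,c_L\}$. Then
\begin{equation}\label{eq:odd}
\odd(D)\sd\odd(D')\subset\pr(D\sd D'),\qquad \nu(\pr(D))\le L\cdot\tilde\nu(D).
\end{equation}

\begin{lemma}\label{lem:monotone}
Let $V\subset M^d\times Y$ be definable, $d\ge1$. There are $L=O(1)$, distinct $c_1,\dots,c_L\in M$, and a monotone set $\widetilde V\subset M^d\times(Y\times M)$ of bounded format, such that $V_x=\odd(\widetilde V_x)$ for all $x$.
\end{lemma}

\begin{proof}
For $x=(x',t)$, let $\ell(x,y)$ be the largest $l\ge0$ for which there are $t\le t_1<\dots<t_l$ such that $(x',t_j,y)\in V$ exactly when $l-j$ is even. By uniform finiteness, $\ell$ is bounded by a constant $L\ge1$. It is non-increasing in $t$.

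We claim that $(x,y)\in V$ if and only if $\ell(x,y)$ is odd. This is clear if $\ell(x,y)=0$. Otherwise, take a longest sequence. Then $(x',t_1,y)\in V$ if and only if $\ell(x,y)$ is odd. The same is true of $(x',t,y)$, since otherwise we could prepend $t$ to the sequence. Now choose any distinct $c_1,\dots,c_L$, and let $\widetilde V=\{(x,y,c_l)\mid 1\le l\le\ell(x,y)\}$.
\end{proof}

\begin{lemma}\label{lem:sandwich}
Let $V\subset M^d\times Y$ be definable and monotone. To each finite $S\subset Y$ one can associate a family $\cW$ of at most $2\,\card(S)+2$ subsets of $M^{d-1}\times Y$ of bounded format, and members $W^-(x),W^+(x)\in\cW$ for each $x=(x',t)$, so that the fibers $V^\pm_x:=(W^\pm(x))_{x'}$ have the following properties.
\begin{enumerate}[(a)]
\item $V_x^-\subset V_x\subset V_x^+$, and $V_x^+\setminus V_x^-$ is disjoint from $S$.
\item If $S$ is formed by $b$ independent samples from a distribution $\nu$, then $\E\,\nu(V_x^+\setminus V_x^-)\le2/(b+1)$ for every $x$.
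\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cW$ consist of $\emptyset$, of $M^{d-1}\times Y$, and of the sets
\[
W_s^-=\{(x',y)\mid I(x',y)\supseteq I(x',s)\},\qquad
W_s^+=\{(x',y)\mid I(x',y)\supsetneq I(x',s)\}
\]
for $s\in S$. Fix $x=(x',t)$. The sets $I(x',y)$ are linearly ordered by inclusion, and $y\in V_x$ if and only if $t\in I(x',y)$. Put $W^-(x)=W_s^-$, where $s\in S\cap V_x$ has the smallest $I(x',s)$; if $S\cap V_x=\emptyset$, put $W^-(x)=\emptyset$. Put $W^+(x)=W^+_s$, where $s\in S\setminus V_x$ has the largest $I(x',s)$; if $S\subset V_x$, put $W^+(x)=M^{d-1}\times Y$. Then (a) holds.

For (b), let $s_0,\dots,s_b$ be independent samples and $S=\{s_1,\dots,s_b\}$. If $s_0\in V_x\setminus V_x^-$, then $j=0$ is the unique index minimizing $I(x',s_j)$ among those with $s_j\in V_x$. By symmetry this has probability at most $1/(b+1)$. If $s_0\in V_x^+\setminus V_x$, then $j=0$ is the unique index maximizing $I(x',s_j)$ among those with $s_j\notin V_x$, and the same bound applies.
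\end{proof}

\subsection{Rounding by a random sample}
The last two lemmas recover the known fact \cite{ADHMS} that there are only $O(\card(S)^d)$ traces $V_x\cap S$ on a nonempty finite set $S$. Indeed, by Lemma \ref{lem:monotone} we may take $V$ monotone. Each trace is then the trace of a fiber of a member of $\cW$, and we use induction on $d$. In particular, the family of fibers of $V$ has VC dimension $O(1)$. This is the only property needed for the next lemma, which is a form of the prediction bound of \cite{HLW}. Its proof is recalled in the appendix.

\begin{lemma}\label{lem:round}
Let $V\subset M^d\times Y$ be definable, and let $\mu,\nu$ be distributions on $M^d$ and $Y$. To each finite $T\subset Y$ one can associate a map $\rho_T$, from subsets of $Y$ to fibers of $V$, such that:
\begin{enumerate}[(a)]
\item $\rho_T(B)$ depends only on $B\cap T$;
\item if $T$ is formed by $a\ge1$ independent samples from $\nu$, then
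\[
\E\sum_x\mu(x)\,\nu(V_x\sd\rho_T(V_x))\le K/a,
\]
where $K\ge1$ is a constant.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:container}]
We use induction on $d$. For $d=0$ there is only one fiber; let $\cB$ consist of it, and let $\cC=\emptyset$. Let $d\ge1$. It suffices to treat monotone $V$. Indeed, the lemma for $\widetilde V$, $\tilde\nu$ and $Lr$ gives two families, and by \eqref{eq:odd} their images under $\odd$ and $\pr$, respectively, work for $V$, $\nu$ and $r$.

So let $V$ be monotone, take $K$ from Lemma \ref{lem:round}, and put
\[
a=\lceil8Kr/\eta\rceil,\qquad b=\lceil4N_d(a+2r)/\eta\rceil.
\]
Note that $r\le b=O(r)$. By Lemma \ref{lem:sandwich} we can fix $S$, with $\card(S)\le b$, such that
\[
\sum_x\mu(x)\,\nu(V_x^+\setminus V_x^-)\le2/b.
\]

Consider a sign $\sigma\in\{-,+\}$ and a set $W\in\cW$ such that the event $W^\sigma(x)=W$ has positive $\mu$-measure. Apply the induction hypothesis to $W$, to the distribution of $x'$ conditioned on this event, and to $\nu$, with $b$ and $\eta/4$ in place of $r$ and $\eta$. Let $\cB'$ and $\cC'$ be the unions of the resulting families over all $\sigma$ and $W$. They have $O(b\cdot b^{d-1})=O(r^d)$ members, all of bounded format, and the members of $\cC'$ have measure at most $1/b$.

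For each sign, the exceptional points have total measure at most $\eta/4$. So there is a set $X$ with $\mu(X)\ge1-\eta/2$, and for each $x\in X$ there are $B_x^-,B_x^+\in\cB'$, such that each of $V_x^-\sd B_x^-$ and $V_x^+\sd B_x^+$ is covered by at most $N_{d-1}$ members of $\cC'$. The three sets $V_x,B_x^-,B_x^+$ agree outside
\[
G_x=(V_x^+\setminus V_x^-)\cup(V_x^-\sd B_x^-)\cup(V_x^+\sd B_x^+),
\]
and
\[
\sum_{x\in X}\mu(x)\,\nu(G_x)\le\frac{2+2N_{d-1}}b=\frac{N_d}b.
\]

With all of this fixed, let $T$ be formed by $a$ independent samples from $\nu$, and write $\rho=\rho_T$. Call $x\in X$ \emph{good} if
\begin{equation}\label{eq:good}
T\cap G_x=\emptyset,\qquad\nu(G_x)\le\frac1{2r},\qquad\nu(V_x\sd\rho(V_x))\le\frac1{2r}.
\end{equation}
By the union bound and Markov's inequality, the expected measure of the set of points of $X$ that are not good is at most
\[
\frac{aN_d}b+\frac{2rN_d}b+\frac{2rK}a\le\frac\eta2.
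\]
Fix $T$ so that the good points have measure at least $1-\eta$, and define
\[
\cB=\{\rho(B')\mid B'\in\cB'\},\qquad
\cC=\cC'\cup\{B'\sd\rho(B')\mid B'\in\cB',\ \nu(B'\sd\rho(B'))\le1/r\}.
\]
These families have $O(r^d)$ members of bounded format, and (a) holds.

Let $x$ be good and put $B=\rho(V_x)$. By the first condition in \eqref{eq:good}, the sets $V_x,B_x^-,B_x^+$ have the same trace on $T$. Hence $B=\rho(B_x^-)=\rho(B_x^+)\in\cB$. The other two conditions give $\nu(B_x^\pm\sd B)\le1/r$, so both sets $B_x^\pm\sd B$ belong to $\cC$. Finally, since $V_x^-\subset V_x\subset V_x^+$,
\begin{align*}
V_x\sd B&\subset(V_x^+\setminus B)\cup(B\setminus V_x^-)\\
&\subset(V_x^+\sd B_x^+)\cup(B_x^+\sd B)\cup(V_x^-\sd B_x^-)\cup(B_x^-\sd B).
\end{align*}
The last set is covered by at most $2N_{d-1}+2=N_d$ members of $\cC$, which proves (b).
\end{proof}

\subsection{Relations of positive density}
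The following lemma is known: see \cite{CS}, and \cite{APPRS,Basu} for earlier cases. We include a proof, since it follows quickly from Lemmas \ref{lem:monotone} and \ref{lem:sandwich}.

\begin{lemma}\label{lem:dense}
Let $V\subset M^{d_1}\times\dots\times M^{d_k}$ be definable, and let $\mu_i$ be distributions on $M^{d_i}$ with $(\mu_1\times\dots\times\mu_k)(V)\ge\eta>0$. There are sets $D_i\subset M^{d_i}$ of bounded format such that $D_1\times\dots\times D_k\subset V$ and $\mu_i(D_i)\ge c$ for all $i$, where $c>0$ is a constant.
\end{lemma}

\begin{proof}
We first prove a claim. For $V,\mu,\nu,\eta$ as in Lemma \ref{lem:container}, there is a family of $O(1)$ sets of bounded format which contains, for each $x$ in the support of $\mu$, sets $B_x^-\subset V_x\subset B_x^+$, in such a way that
\[
\sum_x\mu(x)\,\nu(B_x^+\setminus B_x^-)\le\eta.
\]
This is trivial for $d=0$. Let $d\ge1$, and suppose first that $V$ is monotone. Use Lemma \ref{lem:sandwich} with $b=\lceil6/\eta\rceil$ to make the mean of $\nu(V_x^+\setminus V_x^-)$ at most $\eta/3$. Apply the induction hypothesis, with $\eta/3$, to each sign and each $W\in\cW$, conditioning as in the previous proof. Take for $B_x^-$ the inner approximation of $V_x^-$, and for $B_x^+$ the outer approximation of $V_x^+$. For general $V$, take $\widetilde B_x^-\subset\widetilde V_x\subset\widetilde B_x^+$ for $\tilde\nu$ and $\eta/L$, and put $G_x=\pr(\widetilde B_x^+\setminus\widetilde B_x^-)$. By \eqref{eq:odd}, the sets $\odd(\widetilde B_x^-)\setminus G_x$ and $\odd(\widetilde B_x^-)\cup G_x$ are as claimed.

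We now use induction on $k$, the case $k=1$ being trivial. Apply the claim to $\mu_1$ and $\nu=\mu_2\times\dots\times\mu_k$, with $\eta/2$. The mean of $\nu(B_x^-)$ is at least $\eta/2$, so $\nu(B_x^-)\ge\eta/4$ on a set of $\mu_1$-measure at least $\eta/4$. As $B_x^-$ takes $O(1)$ values, there is one value $B$ with $\nu(B)\ge\eta/4$ for which the measure of $D_1=\{x\mid B\subset V_x\}$ is at least a positive constant. Apply the induction hypothesis to $B$.
\end{proof}

\section{Proof of Theorem \ref{thm:box}}\label{sec:box}

To avoid rounding to integers, we replace finite sets by atomless probability spaces.

\begin{definition}
A \emph{configuration} consists of atomless probability spaces $(\Omega_i,\mu_i)$ and measurable maps $p_i:\Omega_i\to M^{d_i}$ with finite range, for $1\le i\le k$. We write $(\Omega,\mu)$ for the product space, and we denote a subset of $M^{d_1}\times\dots\times M^{d_k}$ and its preimage in $\Omega$ by the same letter. A \emph{box of shape} $(s_1,\dots,s_k)$ is a product $A=A_1\times\dots\times A_k$ of measurable sets with $\mu_i(A_i)=s_i>0$. The \emph{density} of $V$ in $A$ is $\mu(V\cap A)/\mu(A)$.
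\end{definition}

A box, with its normalized measures, is again a configuration. Since $\mu_i$ is atomless, for $0<s\le1$ any measurable $X\subset\Omega_i$ can be covered by at most $1+\mu_i(X)/s$ sets of measure exactly $s$.

\begin{lemma}\label{lem:cover}
Let $k\ge1$, let $V\subset M^{d_1}\times\dots\times M^{d_k}$ be definable, with all $d_i\ge2$, and let $0<\eta\le1\le r$. Fix a configuration and a finite measure $\lambda$ on $\Omega$ with $\lambda(\Omega\setminus V)=0$. There are
\[
O\big((1+r\mu(V))\,r^{d_1+\dots+d_{k-1}}\big)
\]
boxes of shape $(r^{-d_1},\dots,r^{-d_{k-1}},r^{-1})$ whose union has $\lambda$-measure at least $(1-\eta)\lambda(\Omega)$.
\end{lemma}

\begin{proof}
We use induction on $k$. For $k=1$, cover $V$ by at most $1+r\mu(V)$ sets of measure $1/r$. For $k\ge2$, let $(\Omega',\nu)$ be the product of the last $k-1$ spaces. Put $N=N_{d_1}$, and write $V_\omega=V_{p_1(\omega)}$ for $\omega\in\Omega_1$. Partition $\Omega_1$ into the sets
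\[
X_0=\{\omega\mid r\nu(V_\omega)<2\},\qquad
X_h=\{\omega\mid 2^h\le r\nu(V_\omega)<2^{h+1}\}\quad(1\le h\le\log_2r).
\]
By Fubini's theorem,
\begin{equation}\label{eq:dyadic}
\sum_h2^h\mu_1(X_h)\le1+r\mu(V).
\end{equation}

Fix $h$ with $\lambda(X_h\times\Omega')>0$. Apply Lemma \ref{lem:container} with $r/2^h$ and $\eta/2$ in place of $r$ and $\eta$. The first distribution is the image in $M^{d_1}$ of the normalized restriction of $\lambda$ to $X_h\times\Omega'$, and the second is the image of $\nu$. If $\omega\in X_h$ and $p_1(\omega)$ satisfies (b) of that lemma, then the corresponding set $B$ has
\[
\nu(B)\le\nu(V_\omega)+N2^h/r\le(N+2)2^h/r.
\]
Let $\cD_h$ consist of the members of $\cB\cup\cC$ of measure at most $(N+2)2^h/r$. For each such $\omega$, the fiber $V_\omega$ is covered by at most $N+1$ members of $\cD_h$. Fix one such cover, depending only on $p_1(\omega)$.

For each $D\in\cD_h$, cover the set of those $\omega\in X_h$ whose cover uses $D$ by sets $A\subset\Omega_1$ of measure $r^{-d_1}$. The number of pairs $(A,D)$ needed is at most
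\[
\card(\cD_h)+(N+1)r^{d_1}\mu_1(X_h)=O\big(r^{d_1}(2^{-hd_1}+\mu_1(X_h))\big).
\]
List the pairs obtained for all $h$ as $(A_j,D_j)$, $j=1,2,\dots$. The union of the sets $A_j\times D_j$ has $\lambda$-measure at least $(1-\eta/2)\lambda(\Omega)$. By \eqref{eq:dyadic} and $d_1\ge2$,
\begin{equation}\label{eq:weight}
\begin{split}
\sum_j(1+r\nu(D_j))&=O\Big(r^{d_1}\sum_h\big(2^{-h(d_1-1)}+2^h\mu_1(X_h)\big)\Big)\\
&=O\big(r^{d_1}(1+r\mu(V))\big).
\end{split}
\end{equation}

Let $\lambda_j$ be the projection to $\Omega'$ of the restriction of $\lambda$ to
\[
(A_j\times D_j)\setminus\bigcup_{l<j}(A_l\times D_l).
\]
Apply the induction hypothesis to $D_j$ and $\lambda_j$, with $\eta/2$, and multiply the resulting boxes by $A_j$. The constants are uniform in $j$, because the $D_j$ have bounded format. In total we miss $\lambda$-measure at most $\eta\lambda(\Omega)$, and \eqref{eq:weight} gives the required bound on the number of boxes.
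\end{proof}

\begin{lemma}\label{lem:increment}
Let $V$ and $r$ be as in Lemma \ref{lem:cover}. Every configuration has a box of shape $(r^{-d_1},\dots,r^{-d_{k-1}},r^{-1})$ in which $V$ has density at least $c_0\min\{1,r\mu(V)\}$, where $0<c_0\le1$ is a constant.
\end{lemma}

\begin{proof}
Put $e=d_1+\dots+d_{k-1}$. Apply Lemma \ref{lem:cover} with $\eta=1/2$ and with $\lambda$ the restriction of $\mu$ to $V$. Half of $V$ is covered by $O((1+r\mu(V))r^e)$ boxes, each of measure $r^{-e-1}$. In one of them the density is at least a constant times $r\mu(V)/(1+r\mu(V))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:box}]
Decompose each $E_i$ into cells. A cell of dimension at most $d_i$ admits a definable injection into $M^{d_i}$ \cite[Chapter 3]{Dries}; fix one for each cell. By the pigeonhole principle, there are cells $Z_i\subset E_i$ whose product contains at least $\gamma\,n_1\cdots n_k/r$ points of $V\cap(P_1\times\dots\times P_k)$. Here $0<\gamma\le1$ depends only on the numbers of cells. Let $\theta_i:Z_i\to M^{d_i}$ be the chosen injections, and pick $z_i\in M^{d_i}\setminus\theta_i(P_i\cap Z_i)$.

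Let $V'$ be the image of $V\cap(Z_1\times\dots\times Z_k)$ under $\theta_1\times\dots\times\theta_k$, with every tuple whose $i$-th entry is $z_i$ for some $i$ removed. It has a format independent of the sets $P_i$. Give $\Omega_i=P_i\times[0,1]$ the uniform measure, and let $p_i(q,t)$ be $\theta_i(q)$ if $q\in Z_i$, and $z_i$ otherwise. In this configuration $\mu(V')\ge\gamma/r$.

Apply Lemma \ref{lem:increment} to $V'$ a total of $k$ times, each time inside the previous box. At step $j$, use the parameter $r_j$, and let the $j$-th factor play the role of the last one. By induction on $j$, the density after step $j$ is at least $c_0^j\gamma/(r_{j+1}\cdots r_k)$, where $c_0$ is the least of the $k$ constants. We end with a box in which $V'$ has density at least $c_0^k\gamma$, and whose $i$-th side has measure
\[
r_i^{-1}\prod_{j\ne i}r_j^{-d_i}=r_i^{d_i-1}r^{-d_i}.
\]

Apply Lemma \ref{lem:dense} to the images under the $p_i$ of the normalized measures on these sides. We get nonempty sets $D_i$ with $D_1\times\dots\times D_k\subset V'$ and
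\[
\mu_i(p_i^{-1}(D_i))\ge c\,r_i^{d_i-1}r^{-d_i}.
\]
Since $z_i\notin D_i$, the left side equals $\card(A_i)/n_i$, where $A_i=P_i\cap\theta_i^{-1}(D_i)$. Since the $\theta_i$ are injective, $A_1\times\dots\times A_k\subset V$.
\end{proof}

\section{Proof of Theorem \ref{thm:lower}}\label{sec:lower}

For $a_0,\dots,a_d\in\mathbb{R}^d$, let $\Delta(a_0,\dots,a_d)$ be the absolute value of the determinant with rows $(a_i,1)$. Put
\[
s(m,u)=\frac{u}{2^{d+3}m}\,m^{-2(d+1)/u}.
\]
We need a variant of the Heilbronn-type lemma of Chazelle \cite{Cha}.

\begin{lemma}\label{lem:heilbronn}
Let $2d+2\le u\le m$. There is a set of $m$ points in $[0,1]^d$ such that any $u$ of them include points $a_0,\dots,a_d$ with $\Delta(a_0,\dots,a_d)>s(m,u)$.
\end{lemma}

\begin{proof}
Put $s=s(m,u)$ and $l=u-d-1\ge u/2$. Choose the points independently and uniformly; almost surely they are in general position. Suppose that some $u$ of them violate the conclusion, and choose $a_0,\dots,a_d$ among these maximizing $\Delta$. By Cramer's rule, the other $l$ points lie in the parallelepiped
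\[
a_0+\sum_{i=1}^d[-1,1]\cdot(a_i-a_0),
\]
whose volume is $2^d\Delta(a_0,\dots,a_d)\le2^ds$. Summing over the indices of these points, and conditioning on $a_0,\dots,a_d$, we bound the probability of a violation by
\[
m^{d+1}\binom ml(2^ds)^l\le m^{d+1}\Big(\frac{e\,m\,2^ds}l\Big)^l\le m^{d+1}\Big(\frac e4\,m^{-2(d+1)/u}\Big)^l<1.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Let $F(x,y)=x_1y_1+\dots+x_{d-1}y_{d-1}+x_d+y_d$. Take $P$ and $Q$ from Lemma \ref{lem:heilbronn}, for $(m,u)$ and $(n,v)$ respectively, and define $0<\delta\le1$ by
\[
(d+1)!\,\delta^{d+1}=s(m,u)\,s(n,v).
\]
The values of $F$ on $P\times Q$ lie in $[0,d+1]$, which is covered by at most $(d+1)/\delta$ intervals of length $2\delta$. Translating $P$ along the last axis adds a constant to $F$ and does not change $\Delta$. So we may assume that $|F|\le\delta$ on at least $\delta mn/(d+1)$ pairs of $P\times Q$. This number has the form stated in the theorem.

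Suppose that $|F|\le\delta$ on $A\times B$, where $A\subset P$ and $B\subset Q$ have $u$ and $v$ points. Choose $a_0,\dots,a_d\in A$ and $b_0,\dots,b_d\in B$ as in Lemma \ref{lem:heilbronn}. Since $F(x,y)$ is the scalar product of $(x_1,\dots,x_d,1)$ and $(y_1,\dots,y_{d-1},1,y_d)$,
\[
\big|\det\big(F(a_i,b_j)\big)_{i,j}\big|=\Delta(a_0,\dots,a_d)\,\Delta(b_0,\dots,b_d)>(d+1)!\,\delta^{d+1}.
\]
This is impossible, as all entries have absolute value at most $\delta$.

Finally, in both $P$ and $Q$, multiply the first $d-1$ coordinates by $\delta^{-1/2}$ and the last one by $\delta^{-1}$. The condition $|F|\le\delta$ becomes $|F|\le1$.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{lem:round}]
We follow \cite{Hau}, and use this fact from \cite{HLW,Hau}. If $F\subset\{0,1\}^{a+1}$ has VC dimension at most $h$, then the graph on $F$ joining vectors that differ in exactly one coordinate has at most $h\cdot\card(F)$ edges. The same bound applies to every subset of $F$. By repeatedly deleting a vertex of least degree, we can therefore orient the edges so that all out-degrees are at most $2h$.

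Let $h=O(1)$, $h\ge1$, bound the VC dimension of the family of fibers of $V$. Given $T$, partition the support of $\mu$ into classes according to $V_x\cap T$. In each class $X$, choose $z\in X$ minimizing $\sum_{x\in X}\mu(x)\,\nu(V_x\sd V_z)$, and put $\rho_T(B)=V_z$ whenever $B\cap T=V_z\cap T$. Send all remaining sets $B$ to one fixed fiber. Then (a) holds.

Let $y_0,\dots,y_a$ be independent samples from $\nu$. For $0\le i\le a$, choose $x$ according to $\mu$, and then choose $z$ according to $\mu$, conditioned on $V_z$ agreeing with $V_x$ at every $y_j$ with $j\ne i$. Let $\pi_i$ be the probability that $y_i\in V_x\sd V_z$. A minimum is at most an average, so the expectation in (b) is at most $\pi_0$. By symmetry all the $\pi_i$ are equal.

Now condition on $y_0,\dots,y_a$. Let $w$ be the image of $\mu$ under the map $x\mapsto(\mathbf{1}_{V_x}(y_j))_{0\le j\le a}$, and let $F$ be its support, which has VC dimension at most $h$. The sum over $i$ of the conditional probabilities is
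\[
\sum_{\{f,g\}}\frac{2w(f)w(g)}{w(f)+w(g)}\le2\sum_{\{f,g\}}\min\{w(f),w(g)\}\le4h,
\]
where $\{f,g\}$ runs over the edges of the graph on $F$, and in the last step each edge is charged to its tail. Hence $\pi_0\le4h/(a+1)$, and (b) holds with $K=4h$.
\end{proof}

\end{document}
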